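# A short proof of Taubes's theorem on Seiberg–Witten Floer homology and closed Reeb orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taubes proved that the Seiberg–Witten Floer homology of a contact 3-manifold, in any Spin$^c$ structure, detects closed Reeb orbits. We give a short proof of the full theorem. The main new step is a spectral flow estimate that is linear in the energy. It is proved by deforming the spinor to one of constant length and applying an $SU(2)$ gauge transformation.

## 1. Introduction

Let $M$ be a closed connected 3-manifold with a contact form $a$, oriented by $a\wedge da$, and let $v$ be the Reeb field. An *orbit set* is a finite sum $\sum m_j\gamma_j$ of closed orbits of $v$ with positive integer weights. The contact form assigns a Spin$^c$ structure $\mathfrak s_e$ to each $e\in H^2(M;\mathbb Z)$. Write $HM(e)$ for the Kronheimer–Mrowka group $\widehat{HM}_*(M,\mathfrak s_e;\mathbb Z)$. When $c_1(\mathfrak s_e)$ is not torsion, this is the Floer homology used in [T2].

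**Theorem 1 (Taubes).** *Suppose that no nonempty orbit set represents the Poincaré dual of $e$. Then $HM(e)=0$ if $e\neq0$, and $HM(e)\cong\mathbb Z$ if $e=0$.*

This is the contrapositive of [T2, Theorem 1.1], since a group that needs two or more generators, or that vanishes when tensored with $\mathbb Q$, is not $\mathbb Z$. No nondegeneracy of $a$ is assumed.

We include the case where $c_1(\mathfrak s_e)$ is torsion. There $HM(e)$ is nonzero in infinitely many degrees [KM, Corollary 35.1.3], so a nonempty orbit set always exists. This is the main theorem of [T1], and it contains the Weinstein conjecture in dimension three.

### Previous work

The simplest proof known to me is Taubes's own [T1, T2]; see [H1] for an exposition of the torsion case. The isomorphism with embedded contact homology [T3] builds on it. A 2026 survey [H2] records that Taubes's argument is still the only proof of the Weinstein conjecture for all 3-manifolds.

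Taubes deforms the Seiberg–Witten equations by a large parameter $r$. He compares three quantities attached to a solution: the energy $\mathcal E$, the Chern–Simons invariant $cs$, and the spectral flow $f$ of the Hessian $H$. His proof has five substantial parts.

1. The bound $|cs-4\pi^2f|\le Cr^{31/16}$, proved with heat kernels. Cristofaro-Gardiner and Savale [CS], working in the torsion case, improved the exponent to $3/2$ using eta invariants.
2. The bound $|cs-4\pi^2f|\le Cr^{2/3}(1+|\mathcal E|)^{4/3}(\ln r)^C$, proved by a multiscale covering argument [T2, §3].
3. A bifurcation analysis of the Floer complex as $r$ varies [T2, §2].
4. The convergence of bounded-energy solutions to orbit sets, proved using the vortex equations [T1, §6].
5. For $e=0$, a large-$r$ analysis of instantons on $\mathbb R\times M$ [T2, Proposition 2.9 and §5].

### What is new

**Theorem 2.** *For large $r$, every solution of the deformed equations (2.1), including reducible and degenerate ones, satisfies*
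$$|cs-4\pi^2 f|+\dim\ker H\le C\,r^{1/2}(1+|\mathcal E|).$$

Since $|\mathcal E|\le Cr$, this bound is at least as strong as all those in parts 1 and 2. Its proof needs no heat kernels or eta invariants. Because it is linear in $\mathcal E$, it makes the Floer action uniformly comparable to $-r\mathcal E/2$ in each degree. The energy bound then becomes Gronwall's inequality, and part 5 is replaced by the observation that there is a gap in the action. We also replace part 3 by a short continuation estimate, and part 4 by an argument with an invariant measure.

### Inputs and credits

No estimate or theorem from [T1], [T2] or embedded contact homology is used. Besides basic elliptic theory, the proof of Theorem 1 uses three general results, each stated where it is needed:

- the Atiyah–Singer theorem on $S^1\times M$;
- the construction of Floer homology in [KM];
- the Łojasiewicz–Simon inequality.

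The overall strategy is Taubes's, as are the min-max over $r$, the Weitzenböck estimates of §2 and the 2-form in Lemma 4. The relation between Floer gradings and unit spinors is due to Kronheimer and Mrowka [KM, §28], and Theorem 2 can be seen as a quantitative form of it. Lemma 6 is a Birman–Schwinger bound. The colouring argument in Lemma 7 follows Donaldson [D]. Limiting invariant measures were introduced in this setting by Taubes and are studied in [EPT]. Using continuation maps to control min-max values is standard in Floer theory; see [CPZ] for a Seiberg–Witten version.

## 2. The equations

Fix a metric with $|a|=1$ and $da=2{*a}$, so that $v$ is dual to $a$. Clifford multiplication satisfies
$$\operatorname{cl}(\xi)\operatorname{cl}(\xi')=-\langle\xi,\xi'\rangle-\operatorname{cl}(*(\xi\wedge\xi')).$$
The canonical spinor bundle is $\mathbb C\oplus K^{-1}$, with $\operatorname{cl}(a)=\operatorname{diag}(i,-i)$. Give it the canonical Spin$^c$ connection, for which $\psi_I=(1,0)$ is harmonic. Let $F_0$ be the curvature of its determinant line.

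Let $E$ be a Hermitian line bundle with $c_1(E)=e$. The spinor bundle of $\mathfrak s_e$ is $\mathbb S=E\oplus EK^{-1}$. A unitary connection $A$ on $E$ gives covariant derivatives $\nabla$ on $E$ and $\mathbb S$, and a Dirac operator $D_A$. Write a spinor as $\psi=\alpha\psi_I+\beta$, where $\alpha$ is a section of $E$ and $\beta$ is a spinor in the second summand.

Define a real 1-form $\nu(\psi)$ by $\langle\nu(\psi),\xi\rangle=-i\psi^\dagger\operatorname{cl}(\xi)\psi$. Then
$$|\nu|=|\psi|^2,\qquad\langle\nu,a\rangle=|\alpha|^2-|\beta|^2,\qquad\operatorname{cl}(\nu)\psi=i|\psi|^2\psi.$$
For $t\in[0,1]$ consider
$$i*\left(F_A+\tfrac t2F_0\right)=r\,(a-\nu(\psi)),\qquad D_A\psi=0.\tag{2.1}$$
The deformed Seiberg–Witten equations are the case $t=1$. Other values of $t$ are needed only in §5. Put
$$\mathcal E=i\int a\wedge F_A,\qquad w=1-|\alpha|^2,$$
$$\varepsilon=r(w^2+|\beta|^2)+|\nabla\alpha|^2+|\nabla\beta|^2,\qquad N=\int\varepsilon .$$
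Throughout, $r\ge r_0$ for a large $r_0$, which we increase finitely many times. Constants $C$ do not depend on $r$, $t$ or the solution.

**Lemma 3.** *Every solution of (2.1) satisfies:*

(a) $|\psi|\le2$, $\ \varepsilon\le Cr$, $\ |\nabla\psi|\le C(1+\varepsilon)^{1/2}$ *and* $|F_A|\le Cr^{1/2}(1+\varepsilon)^{1/2}$;

(b) $\mathcal E\ge-C$ *and* $C^{-1}(1+N)\le1+|\mathcal E|\le C(1+N)$;

(c) $\int\left(|\nabla\beta|^2+r|\beta|^2+|\nabla_v\alpha|^2\right)\le Cr^{-1}(t^2+N)$.

*Proof.* The Weitzenböck formula is $D_A^2=\nabla^*\nabla+R-\operatorname{cl}(*F_A)$, where $R$ is a fixed endomorphism of the canonical spinor bundle. With (2.1) it gives
$$(\nabla^*\nabla+R)\psi+r(|\psi|^2-1)\alpha\psi_I+r(|\psi|^2+1)\beta=O(t|\psi|).\tag{2.2}$$
Pairing with $\psi$,
$$\tfrac12d^*d|\psi|^2+|\nabla\psi|^2+r\left(|\psi|^4-\langle\nu,a\rangle\right)=O(|\psi|^2).\tag{2.3}$$

(a) At a maximum of $|\psi|$, (2.3) gives $|\psi|^2\le1+C/r$. Hence $|\psi|\le2$ and $|F_A|\le Cr$.

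Multiply the metric by $r$. The curvature of $A$ is then bounded, so on each unit ball the connection form is bounded in $W^{1,4}$ in Coulomb gauge. Elliptic estimates for $D_A\psi=0$ bound $\psi$ in $W^{2,4}\subset C^1$ on a smaller ball. In the original metric, $|\nabla\psi|\le Cr^{1/2}$.

The rest of (a) follows from two comparisons. First, $1+|\nabla\psi|^2$ is comparable to $1+|\nabla\alpha|^2+|\nabla\beta|^2$. Second,
$$|a-\nu|^2=(w-|\beta|^2)^2+4|\beta|^2$$
is comparable to $w^2+|\beta|^2$.

(b) Integrate (2.3), using $|\psi|^4-\langle\nu,a\rangle=|a-\nu|^2-\langle a,a-\nu\rangle$. This gives
$$\int\left(|\nabla\psi|^2+r|a-\nu|^2\right)=\mathcal E+O(1),$$
and (b) follows from the same two comparisons.

(c) Since $(\nabla^*\nabla+R)\psi_I=0$,
$$(\nabla^*\nabla+R)(\alpha\psi_I)=(\nabla^*\nabla\alpha)\psi_I+O(|\nabla\alpha|).$$
Pair (2.2) with $\beta$ and integrate:
$$\int\left(|\nabla\beta|^2+r|\beta|^2\right)\le C\int(|\beta|+|\nabla\alpha|+t)|\beta|\le\frac r2\int|\beta|^2+\frac Cr(t^2+N).$$
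This bounds the first two terms in (c).

The Dirac equation reads $\operatorname{cl}(\nabla\alpha)\psi_I=-D_A\beta$. In an oriented orthonormal frame $(e_1,e_2,v)$ it gives
$$|\nabla_v\alpha|^2+|\nabla_1\alpha+i\nabla_2\alpha|^2=|D_A\beta|^2\le3|\nabla\beta|^2,\tag{2.4}$$
which bounds the third term. ∎

Let $\sigma$ be a fixed smooth function with $\sigma(0)=1$ and $\sigma(1)=0$. Evaluate $\sigma$ and $\sigma'$ at $|\alpha|^2$, and set
$$\Omega=i\sigma F_A+i\sigma'\,\overline{\nabla\alpha}\wedge\nabla\alpha,\qquad\rho=r\sigma w-\sigma'|\nabla\alpha|^2.$$
Where $\alpha\ne0$ we have $d(\nabla\alpha/\alpha)=F_A$. Therefore
$$\Omega=i\,d\Big(\sigma\frac{\nabla\alpha}{\alpha}\Big)\ \text{ where }\alpha\neq0,\qquad\Omega=iF_A-i\,d\Big((1-\sigma)\frac{\nabla\alpha}\alpha\Big)\ \text{ everywhere}.\tag{2.5}$$
The last 1-form is smooth because $\sigma(0)=1$. In particular $\Omega$ is closed. If $\sigma(|\alpha|^2)$ vanishes on the boundary of a disc, Stokes's theorem shows that the integral of $\Omega$ over the disc is $2\pi$ times the winding number of $\alpha$ along the boundary.

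**Lemma 4.** $\|\Omega-\rho\,{*a}\|_{L^1}\le Cr^{-1/2}N^{1/2}(t^2+N)^{1/2}$.

*Proof.* By (2.1), $iF_A=rw\,{*a}+O(r|\beta|+t)$. Also
$$i(\overline{\nabla\alpha}\wedge\nabla\alpha)(e_1,e_2)=|\nabla_1\alpha+i\nabla_2\alpha|^2-|\nabla_1\alpha|^2-|\nabla_2\alpha|^2,$$
so (2.4) gives
$$i\,\overline{\nabla\alpha}\wedge\nabla\alpha=-|\nabla\alpha|^2\,{*a}+O(|\nabla\alpha||\nabla\beta|).$$
Since $|\sigma|\le C|w|$, the pointwise error is at most $C|w|(r|\beta|+t)+C|\nabla\alpha||\nabla\beta|$. Apply Cauchy–Schwarz and Lemma 3(c). ∎

## 3. Bounded energy gives closed orbits

Call a solution *trivial* if $w\le\frac12$ everywhere.

**Proposition 5.** *If there is a sequence of nontrivial solutions with $r_n\to\infty$ and $\mathcal E$ bounded, then a nonempty orbit set represents the Poincaré dual of $e$.*

*Proof.* By Lemma 3(b), $N$ is bounded along the sequence. In this proof constants may depend on that bound. Let $\varphi_s$ be the Reeb flow.

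*Step 1: positivity of $w$ persists along the flow.* Fix $\delta>0$ and put $h_n=\max(w_n-\delta,0)$. Lemma 3 gives
$$|dh_n|\le Cr_n^{1/2},\qquad\int\left(h_n^2+(vh_n)^2\right)\le C/r_n.\tag{3.1}$$
Suppose $w_n(x_n)\ge2\delta$. Let $\Delta_n$ be the geodesic disc of radius $r_n^{-1/2}$ normal to $v$ at $x_n$. By the first bound, $\|h_n\|_{L^2(\Delta_n)}\ge2c\,r_n^{-1/2}$ for some $c=c(\delta)>0$.

For small $\tau$ and large $n$, the flow embeds $\Delta_n\times[0,\tau]$ in $M$ with Jacobian between $\frac12$ and $2$. So for $0\le s\le\tau$,
$$\|h_n\circ\varphi_s-h_n\|_{L^2(\Delta_n)}\le(2s)^{1/2}\|vh_n\|_{L^2(M)}\le C\tau^{1/2}r_n^{-1/2}.$$
Choose $\tau=\tau(\delta)$ so that the right side is at most $c\,r_n^{-1/2}$. Then
$$r_n\int_{\varphi_{[0,\tau]}(\Delta_n)}h_n^2\ge\tfrac12\tau c^2.\tag{3.2}$$

*Step 2: the limit set.* Pass to a subsequence so that the sets $\{w_n\ge\frac18\}$ converge in the Hausdorff sense to a compact set $Z$. Take $\delta=\frac1{16}$.

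Suppose that points $z_1,\dots,z_l\in Z$ have pairwise disjoint segments $\varphi_{[0,\tau]}(z_j)$. For large $n$, the tubes in (3.2) at approximating points are disjoint, so (3.1) bounds $l$. Choose a maximal such family. Then
$$Z\subset\Gamma=\bigcup_j\varphi_{[-\tau,\tau]}(z_j).$$
The set $\Gamma$ is a finite disjoint union of compact flow arcs and closed orbits. Call the closed orbits $\gamma_j$.

*Step 3: an invariant measure.* Take $\sigma$ nonincreasing, equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac78,\infty)$. Then $0\le\rho_n\le C\varepsilon_n$, and both $\rho_n$ and $\Omega_n$ are supported in $\{w_n\ge\frac18\}$. After passing to a subsequence, $\rho_n\,d\mathrm{vol}$ converges weakly to a finite measure $\mu\geq0$ supported in $Z$.

With $\delta=\frac14$ we have $\rho_n\ge r_nh_n^2$. The solutions are nontrivial, so (3.2) shows that $\mu\ne0$.

By Lemma 4, for every 1-form $\zeta$,
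$$\int\zeta\wedge\Omega_n\longrightarrow\int\zeta(v)\,d\mu .$$
Taking $\zeta$ exact shows that $\mu$ is invariant under the flow. Its support is an invariant subset of $\Gamma$, so it lies in the closed orbits. Hence
$$\int\zeta(v)\,d\mu=2\pi\sum_jm_j\int_{\gamma_j}\zeta$$
with real numbers $m_j\ge0$, not all zero.

*Step 4: the weights.* Thicken the components of $\Gamma$ to disjoint balls and solid tori $U_j\cong(\mathbb R/\mathbb Z)\times D^2$. For large $n$ their interiors contain $\{w_n\ge\frac18\}$, and so contain the zeros of $\alpha_n$. The Poincaré dual of $e$ is therefore $\sum d_{j,n}[\gamma_j]$, where $d_{j,n}$ is the winding number of $\alpha_n$ around a meridian disc of $U_j$.

Take $\zeta$ equal to the angular form $ds$ on $U_j$ and zero on the other components. By the remark after (2.5), $\int\zeta\wedge\Omega_n=2\pi d_{j,n}$. Thus the integers $d_{j,n}$ converge to $m_j$, and $d_{j,n}=m_j$ for large $n$. Discard the orbits with $m_j=0$. ∎

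## 4. The spectral flow estimate

### 4.1 An $SU(2)$ symmetry

Regard $\mathbb S$ as a real Euclidean bundle of rank four. The operators $\operatorname{cl}(b)+\phi$, with $b$ a real covector and $\phi\in\mathbb R$, form a copy of the quaternions, over which each fibre of $\mathbb S$ is one-dimensional. So the real isometries of $\mathbb S$ that commute with Clifford multiplication form a bundle $G$ of groups isomorphic to $SU(2)$. It contains the usual $U(1)$, and it *acts simply transitively on unit spinors*. Let $\mathfrak g$ be its bundle of Lie algebras, normed so that $|\vartheta\eta|=|\vartheta||\eta|$ for $\vartheta\in\mathfrak g$ and $\eta\in\mathbb S$.

A *Clifford connection* $B$ is a Euclidean connection on $\mathbb S$ for which $\operatorname{cl}$ is parallel. It need not be complex linear. These connections form an affine space over $\Omega^1(\mathfrak g)$. The curvature of $B$ is the sum of a term determined by the Riemann tensor and a form $\hat F_B\in\Omega^2(\mathfrak g)$. A connection $A$ on $E$ gives a Clifford connection, with $\hat F_A=F_A+\frac12F_0$.

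Fix a connection $A_0$ on $E$. Let $cs$ be the $SU(2)$ Chern–Simons function, normalised by
$$cs(A_0)=0,\qquad d\,cs_B(\vartheta)=2\int\langle\vartheta\wedge\hat F_B\rangle.$$
For connections on $E$ it is the usual $cs(A)=-\int(A-A_0)\wedge(\hat F_A+\hat F_{A_0})$.

For a Clifford connection $B$ and a spinor $\Psi$, define a self-adjoint elliptic operator on $(T^*M\oplus\mathbb R)\oplus\mathbb S$ by
$$H_{B,\Psi}=\begin{pmatrix}Q&T_\Psi^*\\T_\Psi&D_B\end{pmatrix},$$
where
$$Q(b,\phi)=(*db-d\phi,\,-d^*b),\qquad T_\Psi(b,\phi)=(\operatorname{cl}(b)+\phi)\Psi .$$
Let $f(B,\Psi)$ be the real spectral flow from $H_{A_0,0}$ to $H_{B,\Psi}$, counting zero eigenvalues at the ends as positive. It does not depend on the path.

For a solution $(A,\psi)$ of (2.1), the symbols $H$ and $f$ refer to the pair $(A,\sqrt{2r}\,\psi)$. After all variables are multiplied by $i$, this $H$ is the usual extended Hessian, that is, the gauge-fixed linearisation of (2.1).

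**Invariance.** *The function $\Theta(B,\Psi)=cs(B)-4\pi^2f(B,\Psi)$ is invariant under every section $g$ of $G$.*

Indeed, $H_{gB,g\Psi}$ is the conjugate of $H_{B,\Psi}$ by $1\oplus g$. Scaling $\Psi$ to zero shows that $f(gB,g\Psi)-f(B,\Psi)$ is the spectral flow from $D_B$ to $D_{gB}$.

If $S_0$ is the spinor bundle of a spin structure, then $\mathbb S\otimes_{\mathbb R}\mathbb C=S_0\otimes V$ for an $SU(2)$ bundle $V$. Clifford connections are the $SU(2)$ connections on $V$, and $D_B$ complexifies to the twisted Dirac operator. The spectral flow is the index of the Dirac operator on $S^1\times M$ twisted by the mapping torus $V_g$ [APS, §7]. By the Atiyah–Singer theorem this index is
$$\int_{S^1\times M}\operatorname{ch}_2(V_g)=\frac{cs(gB)-cs(B)}{4\pi^2},$$
which proves the invariance.

**The spinor acts as a mass.** The operator $Q$ has symbol
$$q_\xi(b,\phi)=(*(\xi\wedge b)-\phi\xi,\ \langle\xi,b\rangle).$$
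The Clifford relation gives $T_\Psi q_\xi=-\operatorname{cl}(\xi)T_\Psi$. So the off-diagonal part of $H_{B,\Psi}$ anticommutes with the symbol of the diagonal part. The cross terms in $H_{B,\Psi}^2$ therefore have order zero and size $O(|\nabla_B\Psi|)$. Moreover $T_\Psi^*T_\Psi$ and $T_\Psi T_\Psi^*$ both equal $|\Psi|^2$, and $Q^2$ is the Hodge Laplacian. The Weitzenböck formulas now give
$$\|H_{B,\Psi}h\|_2^2\ge\int|\nabla h|^2+\int\Big(|\Psi|^2-C\big(1+|\hat F_B|+|\nabla_B\Psi|\big)\Big)|h|^2.\tag{4.1}$$

**Unit spinors.** For each unit spinor $u$ there is a unique Clifford connection $B_u$ making $u$ parallel. Its full curvature annihilates $u$, so $|\hat F_{B_u}|\le C$ independently of $u$. By (4.1), $H_{B_u,mu}$ is invertible for all $m\ge m_0$, with $m_0$ independent of $u$. Any two unit spinors are related by a section $g$ of $G$, and $B_{gu}=gB_u$. Hence there is a single constant $\Theta_0$ such that
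$$\Theta(B_u,mu)=\Theta_0\qquad\text{for every unit spinor }u\text{ and every }m\ge m_0.\tag{4.2}$$
To prove Theorem 2, we deform a solution to such a pair.

### 4.2 Two lemmas

**Lemma 6.** *Let $\nabla$ be a Euclidean connection on a bundle over $M$, let $\kappa\ge1$, and let $U\ge0$ be a bounded function. Suppose that*
$$\int(|\nabla h|^2+\kappa|h|^2)\le\int U|h|^2$$
*for all $h$ in a linear space $W$ of sections. Then $\dim W\le C\kappa^{-1/2}\int U^2$, where $C$ depends only on the Riemannian manifold $M$ and the rank.*

*Proof.* Let $P=\nabla^*\nabla+\kappa$. For any section $h$, Kato's inequality and the maximum principle give $|h|\le y$, where $y=(d^*d+\kappa)^{-1}|Ph|$. Sobolev interpolation gives
$$\|y\|_\infty\le C\|y\|_2^{1/4}\|y\|_{W^{2,2}}^{3/4}\le C\kappa^{-1/4}\|Ph\|_2 .$$
Thus the integral kernel of $P^{-1}$ satisfies $\int|P^{-1}(x,z)|^2dz\le C\kappa^{-1/2}$ for all $x$.

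By hypothesis, $P^{-1/2}UP^{-1/2}$ has at least $\dim W$ eigenvalues $\ge1$. It has the same nonzero eigenvalues as $U^{1/2}P^{-1}U^{1/2}$. Taking the Hilbert–Schmidt norm and using symmetry,
$$\dim W\le\iint U(x)U(z)|P^{-1}(x,z)|^2\le\iint U(x)^2|P^{-1}(x,z)|^2\le C\kappa^{-1/2}\int U^2.\qquad∎$$

**Lemma 7.** *Let $(A,\psi)$ solve (2.1), and let $X=\{|\psi|\le\frac12\}$. There is a smooth unit spinor $u$ with $u=\psi/|\psi|$ outside $X$ and $|\nabla u|\le Cr^{1/2}$ everywhere.*

*Proof.* This is general position for a rank four bundle over a 3-manifold. Multiply the metric by $r$, so that $\nabla\psi$ and the curvature are bounded.

Fix a small $\delta>0$, independent of $r$, and take a maximal $\delta$-separated subset of $\{|\psi|\le\frac14\}$. The $\delta$-balls $O_j$ about its points cover that set, and the doubled balls lie in $X$. Each doubled ball meets a bounded number of the others. So we can colour them with a bounded number $n$ of colours, in such a way that doubled balls of the same colour are disjoint.

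On each doubled ball, trivialise $\mathbb S$ by radial parallel transport; the connection form is then bounded. Choose a cutoff $\chi_j$ supported there, with values in $[0,1]$, equal to $1$ on $O_j$, and with $|d\chi_j|\le C$.

We construct spinors $\psi_l$ and constants $c_l>0$, the latter independent of $r$ and the solution, with two properties:

- $|\nabla\psi_l|\le C$;
- $|\psi_l|\ge c_l$ on $\{|\psi|\ge\frac14\}$ and on all balls $O_j$ of colour at most $l$.

Start with $\psi_0=\psi$ and $c_0=\frac14$. If $O_j$ has colour $l$, then $\psi_{l-1}:O_j\to\mathbb R^4$ has bounded Lipschitz constant. For $c<1$, the $c$-neighbourhood of its image is covered by $Cc^{-3}$ balls of radius $Cc$, so it has volume at most $Cc$. Hence, for a small enough constant $c_l\le c_{l-1}/2$, some $y_j\in\mathbb R^4$ with $|y_j|\le c_{l-1}/2$ has distance at least $c_l$ from the image. Put
$$\psi_l=\psi_{l-1}-\sum_{O_j\text{ of colour }l}\chi_jy_j.$$
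This has both properties. Finally take $u=\psi_n/|\psi_n|$ and rescale the metric. ∎

### 4.3 Proof of Theorem 2

Take $u$ from Lemma 7. On $X$ we have $w\geq\frac34$, so $\varepsilon\ge r/2$. Outside $X$ we have $|\nabla u|\le2|\nabla\psi|$. Thus
$$|\nabla u|\le C(1+\varepsilon)^{1/2}\le Cr^{1/2}\quad\text{everywhere}.$$

*Moving the connection.* Write $B_u=A-\vartheta$, so that $\vartheta u=\nabla u$ and $|\vartheta|=|\nabla u|$. Along $B(s)=A-s\vartheta$, for $0\le s\le1$,
$$\hat F_{B(s)}=(1-s)\hat F_A+s\hat F_{B_u}-s(1-s)\,\vartheta\wedge\vartheta .$$
By Lemma 3(a), $|\hat F_{B(s)}|\le Cr^{1/2}(1+\varepsilon)^{1/2}\le Cr$. Integrating $d\,cs$ along the path gives
$$|cs(A)-cs(B_u)|\le Cr^{1/2}(1+N).\tag{4.3}$$

Put $m=\lambda\sqrt{2r}$, with $\lambda\geq 1$. By (4.1), $H_{B(s),mu}^2\ge(2\lambda^2-C\lambda-C)r$. Fix the constant $\lambda$ so large that this is positive and $m\ge m_0$. No eigenvalue then crosses zero, so
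$$f(A,mu)=f(B_u,mu).\tag{4.4}$$

*Moving the spinor.* For $0\le s\le 1$ let
$$\Psi_s=\sqrt{2r}\,\big((1-s)\psi+s\lambda u\big),\qquad H_s=H_{A,\Psi_s}.$$
Outside $X$, the spinor $\psi$ is a positive multiple of $u$, so $|\Psi_s|^2\ge r/2$. Hence $|\Psi_s|^2\ge r/2-\varepsilon$ everywhere. Also
$$1+|\hat F_A|+|\nabla\Psi_s|\le Cr^{1/2}(1+\varepsilon)^{1/2}.$$
So for large $r$, (4.1) and the arithmetic–geometric mean inequality give
$$\|H_sh\|_2^2\ge\int|\nabla h|^2+\int\left(\tfrac r4-C\varepsilon\right)|h|^2 .$$

Let $W_s$ be the span of the eigenvectors of $H_s$ with eigenvalue of absolute value at most $\sqrt{r/8}$. Apply Lemma 6 with $\kappa=r/8$ and $U=C\varepsilon$. Since $\varepsilon\le Cr$,
$$\dim W_s\le Cr^{-1/2}\int\varepsilon^2\le Cr^{1/2}N.$$
In particular,
$$\dim\ker H\le Cr^{1/2}N.\tag{4.5}$$

The operator $\partial_sH_s$ has norm at most $Cr^{1/2}$. So $[0,1]$ splits into a bounded number of intervals, on each of which $H_s$ changes by less than $\sqrt{r/8}$ in norm. On such an interval, only eigenvalues that start in $[-\sqrt{r/8},\sqrt{r/8}]$ can cross zero. Therefore
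$$|f(A,\sqrt{2r}\,\psi)-f(A,mu)|\le Cr^{1/2}N.\tag{4.6}$$

Combining (4.2), (4.3), (4.4) and (4.6),
$$|\Theta(A,\sqrt{2r}\,\psi)-\Theta_0|\le Cr^{1/2}(1+N).$$
Together with (4.5) and Lemma 3(b), this proves Theorem 2. ∎

## 5. The trivial solution

**Proposition 8.** *Let $r\ge r_0$ and $t=1$. If $e\neq0$, there is no trivial solution. If $e=0$, there is exactly one up to gauge. It has invertible $H$ and bounded $\mathcal E$, and it depends continuously on $r$.*

*Proof.* Consider a trivial solution for any $t\in[0,1]$, and take $\sigma(s)=1-s$. Then $\rho=rw^2+|\nabla\alpha|^2$. Since $|\alpha|^2\ge\frac12$, the first formula in (2.5) holds globally, and Stokes's theorem gives
$$\Big|\int a\wedge\Omega\Big|\le C\int|w||\nabla\alpha|\le Cr^{-1/2}N.$$
Lemmas 4 and 3(c) now give
$$N\le Cr^{-1/2}N^{1/2}(t^2+N)^{1/2}+Cr^{-1}(t^2+N)\le\tfrac12N+Cr^{-1}(t^2+N).$$
Hence $N\le Ct^2/r$. For large $r$ this has three consequences.

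- The energy is bounded, by Lemma 3(b).
- The operator $H$ is invertible, by (4.5).
- We have $|w|<\frac14$ everywhere. Otherwise $|dw|\le Cr^{1/2}$ would force $N\ge C^{-1}r^{-1/2}$.

Consider the space of triples $(r,t,[A,\psi])$, where $[A,\psi]$ is a gauge class of trivial solutions, and project it to $[r_0,\infty)\times[0,1]$. The projection is proper, by $|\psi|\le2$ and elliptic regularity. It is a local homeomorphism, by the implicit function theorem and the last two consequences. So it is a finite covering.

At $t=0$ we have $N=0$, which means that $\beta=0$ and that $\alpha$ is a parallel unit section of $E$. Conversely, such pairs solve (2.1) with $t=0$. The covering therefore has one sheet if $e=0$, and none otherwise. ∎

## 6. The Floer complex

From now on $t=1$. For a configuration $\mathfrak c=(A,\Psi)$, with $A$ a connection on $E$, put
$$\mathfrak a_r(\mathfrak c)=\tfrac12\big(cs(A)-r\mathcal E(A)\big)+\tfrac12\int\langle D_A\Psi,\Psi\rangle .$$
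This is the Chern–Simons–Dirac functional with an exact perturbation. Its $L^2$ gradient is
$$\big(*\hat F_A+ira-\tfrac i2\nu(\Psi),\ D_A\Psi\big).$$
Its critical points are the pairs $(A,\sqrt{2r}\,\psi)$ with $(A,\psi)$ solving (2.1).

Let $p$ be the divisibility of $c_1(\mathfrak s_e)$ modulo torsion. It is even, and it is zero in the torsion case. The gauge group $\mathcal G=C^\infty(M,S^1)$ shifts $f$ by the elements of $p\mathbb Z$. Let $\mathcal G_0$ be the subgroup that preserves $f$, or equivalently $cs$. We work modulo $\mathcal G_0$. This makes $\mathfrak a_r$ real-valued and unrolls the $\mathbb Z/p$-graded Floer complex into a periodic $\mathbb Z$-graded one.

We use the following parts of the construction in [KM]. None involves the contact condition or the limit $r\to\infty$. Perturbations by closed 2-forms, such as $r\,da$, are covered in [KM, §29].

**(F1) Perturbations** [KM, §11]. There is a Banach space of gauge-invariant functions $\mathfrak q$ satisfying
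$$|\mathfrak q(\mathfrak c)|\le\|\mathfrak q\|,\qquad\|\operatorname{grad}\mathfrak q(\mathfrak c)\|_2\le\|\mathfrak q\|(1+\|\Psi\|_2).$$
(It is a weighted $\ell^1$ span of bounded cylinder functions, and we take the weights large.) If $(r_n,\mathfrak q_n)\to(r,0)$, then any sequence of critical points of $\mathfrak a_{r_n}+\mathfrak q_n$ has a subsequence converging modulo $\mathcal G$ to a critical point of $\mathfrak a_r$. The extended Hessians converge too. A critical orbit with invertible $H$ persists uniquely under small changes of $(r,\mathfrak q)$.

**(F2) The complex** [KM, §§14–16, 22]. For each $r$ and a residual set of $\mathfrak q$, the pair $(r,\mathfrak q)$ is *regular*: it defines a free complex $\mathcal C(r,\mathfrak q)$, finitely generated in each degree, whose $k$-th homology is $HM(e)$ in degree $k$ mod $p$. There are two kinds of generators:

- irreducible critical points of $\mathfrak a_r+\mathfrak q$, of degree $-f$;
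- in the torsion case only, boundary-unstable generators lying over reducible critical points, of degree at most $-f+C$.

Here $f$ is computed with the perturbed Hessian. Between irreducible generators, the differential counts downward gradient trajectories.

**(F3) Continuation** [KM, §§23–26]. Two regular pairs are related by chain maps in both directions, whose composites are chain homotopic to the identity. Between irreducible generators, these maps and homotopies count solutions of
$$\dot{\mathfrak c}=-\operatorname{grad}\big(\mathfrak a_{r(s)}+\mathfrak q(s)\big)(\mathfrak c)\tag{6.1}$$
for paths $(r(s),\mathfrak q(s))$ that are constant near each end of $\mathbb R$. The paths are built from cut-off interpolations by concatenation, convex combination and small perturbation. So if both pairs are within $\delta$ of $(r,0)$, the paths can be taken to have length and speed $O(\delta)$.

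Call the value of $\mathfrak a_r+\mathfrak q$ the *action*.

**Lemma 9.** *Suppose $0\le r(s)\le r_1$, $|\dot r|\le1$ and $\|\mathfrak q(s)\|\le1$. Along a solution of (6.1), the action increases by at most $C(r_1)\int(|\dot r|+\|\dot{\mathfrak q}\|)\,ds$.*

*Proof.* The Weitzenböck formula gives
$$\|\operatorname{grad}\mathfrak a_0\|_2^2=\int\Big(|\hat F_A|^2+\tfrac14|\Psi|^4+|\nabla\Psi|^2+\tfrac14\mathrm{scal}\,|\Psi|^2\Big).$$
By (6.1) and (F1), it follows that
$$\|\hat F_A\|_2+\|\Psi\|_2^2\le C(r_1)\,(1+\|\dot{\mathfrak c}\|_2+\|\Psi\|_2).$$
Hence $|\mathcal E|\le C(r_1)(1+\|\dot{\mathfrak c}\|_2)$. The derivative of the action is therefore
$$-\|\dot{\mathfrak c}\|_2^2-\tfrac12\dot r\,\mathcal E+\dot{\mathfrak q}(\mathfrak c)\le C(r_1)|\dot r|+\|\dot{\mathfrak q}\|.\qquad∎$$

We also need the Łojasiewicz–Simon inequality, in the following form [FM, Theorem 1]. Let $\mathcal F$ be a real-analytic function on a Hilbert space $\mathcal H$, and let $x$ be a critical point at which the Hessian $\mathcal H\to\mathcal H^*$ is Fredholm. Then for some $\theta\in[\frac12,1)$, some $C$, and all $x'$ near $x$,
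$$|\mathcal F(x')-\mathcal F(x)|^\theta\le C\|d\mathcal F(x')\|_{\mathcal H^*}.$$

**Lemma 10.** *Let $r_n\to r$, and let critical points $\mathfrak c_n$ of $\mathfrak a_{r_n}$ converge smoothly to $\mathfrak c$. Then*
$$\mathfrak a_{r_n}(\mathfrak c_n)-\mathfrak a_r(\mathfrak c)=-\tfrac12(r_n-r)\,\mathcal E(\mathfrak c)+o(|r_n-r|).$$

*Proof.* Use null-homotopic gauge transformations to move all the configurations into the slice $d^*(A-A_0)=0$. Complete this slice in $W^{1/2,2}$. Since $W^{1/2,2}\subset L^3$, the function $\mathfrak a_r$ is a continuous cubic polynomial on it. Its Hessian at $\mathfrak c$ is a compact perturbation of $*d\oplus D_A$, so it is Fredholm.

The function $\mathcal E$ is affine, and $d\mathfrak a_r(\mathfrak c_n)=\frac12(r_n-r)\,d\mathcal E$. The inequality above gives
$$\mathfrak a_r(\mathfrak c_n)-\mathfrak a_r(\mathfrak c)=O(|r_n-r|^{1/\theta}).$$
Add to this the identity $\mathfrak a_{r_n}(\mathfrak c_n)-\mathfrak a_r(\mathfrak c_n)=-\frac12(r_n-r)\mathcal E(\mathfrak c_n)$. ∎

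## 7. Proof of Theorem 1

Assume that no nonempty orbit set represents the Poincaré dual of $e$. By Proposition 5 and Lemma 3(b),
$$\inf\{\mathcal E:\text{nontrivial solutions with parameter }r\}\longrightarrow+\infty\quad\text{as }r\to\infty.\tag{7.1}$$
Fix $k\in\mathbb Z$. We compute the Floer homology in degree $k$. Below, "generator" means a generator of degree between $k-2$ and $k+1$. The constants and $r_0$ may depend on $k$.

**Step 1: action is comparable to energy.** By Theorem 2, there is a $C_1$ such that every critical point of $\mathfrak a_r$ with $|f+k|\le\dim\ker H+2$ satisfies
$$|cs|\le C_1r^{1/2}(1+|\mathcal E|).\tag{7.2}$$
Let $\mathcal S_r$ be the set of all critical points of $\mathfrak a_r$ satisfying (7.2). On $\mathcal S_r$ define
$$y=-2\mathfrak a_r/r=\mathcal E-cs/r.$$
For $r\ge4C_1^2$, (7.2) gives $|y-\mathcal E|\le\frac12(1+|\mathcal E|)$, and hence
$$1+|\mathcal E|\le2(1+|y|),\qquad|y-\mathcal E|\le2C_1r^{-1/2}(1+|y|).\tag{7.3}$$

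By (7.1) and Proposition 8, we can now choose $L\ge1$ and increase $r_0$ so that, for $r\ge r_0$,
$$y\le L-1\ \text{ on trivial elements of }\mathcal S_r,\qquad y\ge L+1\ \text{ on nontrivial ones}.\tag{7.4}$$

**Step 2: compactness.** *Let regular pairs $(r_n,\mathfrak q_n)$ converge to $(r,0)$, with $r\ge r_0$, and let $\mathfrak c_n$ be generators of their complexes. Then $\mathfrak c_n$ is irreducible for large $n$, and a subsequence converges modulo $\mathcal G_0$ to a point of $\mathcal S_r$.*

Suppose that infinitely many $\mathfrak c_n$ are reducible. By (F1) and (F2), there is then a reducible solution with $f-\dim\ker H\le C$. But a reducible solution has $A=A_1-\frac{ir}2a$ with $\hat F_{A_1}=0$, and $cs$ is constant on the affine space of such $A_1$. So
$$cs(A)=\tfrac12r^2\operatorname{vol}(M)+O(1),\qquad\mathcal E=O(r).$$
Theorem 2 gives $f-\dim\ker H\ge C^{-1}r^2-Cr^{3/2}$, a contradiction if $r_0$ is large.

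By (F1), a subsequence of $g_n\mathfrak c_n$ converges for some $g_n\in\mathcal G$. The degrees of both $\mathfrak c_n$ and $g_n\mathfrak c_n$ are bounded, so we may assume that the $g_n$ lie in a single coset of $\mathcal G_0$. This gives convergence modulo $\mathcal G_0$. In the limit, $f$ changes by at most $\dim\ker H$, so the limit lies in $\mathcal S_r$. This proves the claim.

The same coset argument, with $cs$ in place of the degree, applies to any sequence $\mathfrak c_n\in\mathcal S_{r_n}$ with $r_n\to r$. Such a sequence also has a subsequence converging modulo $\mathcal G_0$ to a point of $\mathcal S_r$.

**Step 3: a subcomplex and its min-max value.** Let $r>r_0$, and let $(r',\mathfrak q)$ be a regular pair sufficiently close to $(r,0)$. By Step 2 and (7.4), every generator is irreducible and has action at distance more than $1$ from $-Lr'/2$. Call it *low* or *high* according as its action is below or above this level.

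By (F1) and Proposition 8, the high generators correspond bijectively, preserving degree, to the $\mathcal G_0$-orbits of trivial solutions in our range of degrees. The differential decreases action, so the low generators span a subcomplex $\mathcal C'$ in this range.

Fix $j\in\{k-1,k\}$. Define the action of a nonzero chain to be the largest action of a generator occurring in it. Let $\ell(r',\mathfrak q)$ be the least action of a $j$-cycle of $\mathcal C'$ that is not a boundary in $\mathcal C'$. Put $\ell(r',\mathfrak q)=+\infty$ if $H_j(\mathcal C')=0$.

Let $0<\eta<1$. By (F3) and Lemma 9, for any two regular pairs close enough to $(r,0)$, the continuation maps and homotopies raise action by at most $\eta$. They therefore preserve the low subcomplexes, and the maps induce mutually inverse isomorphisms on $H_j(\mathcal C')$. So the two values of $\ell$ are both infinite or differ by at most $\eta$.

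It follows that the limit
$$\ell(r)=\lim_{(r',\mathfrak q)\to(r,0)}\ell(r',\mathfrak q)$$
exists. It also follows that on $(r_0,\infty)$ the function $\ell$ is either identically $+\infty$, or finite and continuous.

**Step 4: the low subcomplex has no homology.** Suppose that $\ell$ is finite, and put $Y(r)=-2\ell(r)/r\ge L$. By Step 2, for each $r$ there is a $\mathfrak c_r\in\mathcal S_r$ with $\mathfrak a_r(\mathfrak c_r)=\ell(r)$. It is nontrivial by (7.4).

Let $r_n\to r$ with $r_n\neq r$. Along a subsequence, $\mathfrak c_{r_n}$ converges modulo $\mathcal G_0$ to some $\mathfrak c\in\mathcal S_r$. By continuity of $\ell$, we have $y(\mathfrak c)=Y(r)$. Along this subsequence, Lemma 10 gives
$$\frac{Y(r_n)-Y(r)}{r_n-r}\longrightarrow\frac{\mathcal E(\mathfrak c)-y(\mathfrak c)}r .$$
By (7.3), this limit has absolute value at most $2C_1r^{-3/2}(1+Y(r))$.

Thus all Dini derivatives of the continuous function $\log(1+Y)$ are bounded in absolute value by $2C_1r^{-3/2}$. This bound is integrable on $(r_0,\infty)$, so $Y$ is bounded. By (7.3), $\mathcal E(\mathfrak c_r)$ is bounded too, contradicting (7.1).

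Hence $\ell\equiv+\infty$ for both values of $j$. That is, $H_k(\mathcal C')=H_{k-1}(\mathcal C')=0$ for regular pairs close to $(r,0)$.

**Step 5: conclusion.** The long exact sequence now gives $H_k(\mathcal C)\cong H_k(\mathcal C/\mathcal C')$.

If $e\ne0$, there are no high generators, so this group is zero.

If $e=0$, the trivial solutions form a single $\mathcal G$-orbit. Their degrees form a class $k_0+p\mathbb Z$, with one $\mathcal G_0$-orbit in each of these degrees. This class is independent of $r$, because the trivial solution varies continuously and has invertible Hessian. Since $p$ is even, the differential of $\mathcal C/\mathcal C'$ vanishes. Thus $H_k(\mathcal C)$ is $\mathbb Z$ if $k\in k_0+p\mathbb Z$, and zero otherwise.

As $k$ was arbitrary, $HM(e)=0$ when $e\neq0$, and $HM(e)\cong\mathbb Z$ when $e=0$. ∎
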